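\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\title[The Becker-D\"oring equations with supercritical mass]{The Becker-D\"oring equations with supercritical mass: coarsening rates and asymptotic behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lifshitz-Slyozov $t^{1/3}$ law for the Becker-D\"oring equations with diffusion-limited coefficients. If the initial distribution is finitely supported, contains monomers and has supercritical mass, then the supersaturation is exactly of order $t^{-1/3}$ at all large times, and the excess mass lies in clusters of volume of order $t$. The only possible limit of the rescaled supersaturation is the constant predicted by Lifshitz and Slyozov. The key point is that a Hopf-Cole transform of the size distribution, built from its cumulative mass, stays monotone. This prevents the clusters from accumulating at the critical size. The remaining estimates come from comparison and entropy arguments.
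\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Becker-D\"oring equations go back to the 1930s \cite{BD} and are a basic model for the kinetics of first-order phase transitions. They describe clusters which grow or shrink by one particle at a time. The same system is expected to account for nucleation, metastability and the late stage known as Ostwald ripening, in which large clusters grow at the expense of small ones. This paper is about the late stage.

The concentrations $c_l(t)$ of clusters of $l$ particles satisfy
\begin{subequations}\label{bd}
\begin{align}
\dot c_l&=J_{l-1}-J_l,\qquad l\ge2,\\
\dot c_1&=-J_1-\sum_{l\ge1}J_l,\label{bd1}
\end{align}
\end{subequations}
where $J_l=a_lc_1c_l-b_{l+1}c_{l+1}$. The \emph{mass} $\rho=\sum lc_l$ is conserved. We take
\begin{equation}\label{coef}
a_l=l^\gamma,\qquad b_l=a_lz_l,\qquad z_l=z_s+ql^{-\gamma},
\end{equation}
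with $z_s,q>0$ and $0<\gamma<1$. The classical case of diffusion-limited growth in three dimensions is $\gamma=1/3$ \cite{P97}. The equilibria with finite mass are
\[
Q_lz^l,\quad 0\le z\le z_s,\qquad\text{where}\quad Q_l:=\frac1{a_l}\prod_{j=2}^l\frac1{z_j}.
\]
The largest one, $\bar c_l:=Q_lz_s^l$, has a finite mass $\rho_s$, called the \emph{critical mass}. We write
\[
u(t):=c_1(t)-z_s
\]
for the \emph{supersaturation}.

For $\rho<\rho_s$ the rate of convergence to equilibrium is well understood \cite{JN,CL,MP,CEL17}. For $\rho>\rho_s$, Ball, Carr and Penrose \cite{BCP} proved that $c_l(t)\to\bar c_l$ for each $l$, so that the excess mass $\rho-\rho_s$ escapes to infinity. Their argument gives no rate. The theory of Lifshitz, Slyozov and Wagner (LSW) \cite{LS,W} predicts that the excess mass lies at sizes of order $t$, and that
\begin{equation}\label{lsw}
u(t)\sim u_*t^{-\gamma},\qquad
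u_*:=\min_{y>0}\frac{q+y}{y^\gamma}=\frac{q^{1-\gamma}}{\gamma^\gamma(1-\gamma)^{1-\gamma}}.
\end{equation}
For $\gamma=1/3$ the radii of the clusters then grow like $t^{1/3}$.

The link between \eqref{bd} and the LSW theory was worked out formally by Penrose \cite{P97} and Vel\'azquez \cite{V}. Niethammer \cite{N} and Schlichting \cite{S} derived the LSW transport equation rigorously as a scaling limit. This does not determine the rate for a fixed solution of \eqref{bd}. Indeed, a Dirac mass at the critical size is a steady state of the LSW equation, and the large-time behavior of that equation depends sensitively on the data \cite{NP}. For the LSW equation itself, Dai and Pego \cite{DP} obtained a time-averaged upper bound on the speed of coarsening by the method of Kohn and Otto \cite{KO}. Conlon \cite{C11} proved pointwise upper and lower bounds under conditions on the tail of the data. Upper bounds for continuous models with diffusion are given in \cite{C10,CDW}. For \eqref{bd}, as far as we know, the coarsening law has remained open.

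We prove it here for every finitely supported initial condition with $c_1(0)>0$ and $\rho>\rho_s$, and in particular for a vapor consisting of monomers only. We show that
\[
C^{-1}t^{-\gamma}\le u(t)\le Ct^{-\gamma}\qquad\text{for all large }t,
\]
and we find the exact order of the number of large clusters, of the moments and of the entropy. There is no smallness condition and no averaging in time. We also prove that if $t^\gamma u(t)$ converges then its limit is $u_*$. We do not prove that the limit exists, nor that the rescaled distribution converges to the LSW profile.

Our use of cumulative sums and comparison is in the spirit of the work of Ca\~nizo, Carrillo, Lauren\c cot and Rosado \cite{CCLR} on the Fokker-Planck equation for bosons. They multiply a density $\varphi$ by the exponential of its cumulative mass,
\begin{equation}\label{hc0}
\psi(r)=\varphi(r)\exp\Big(\int_0^r\varphi\Big).
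\end{equation}
The new unknown obeys a simpler equation, while conservation of mass keeps the exponential factor bounded. General solutions are then reached by comparison. In our problem the analogue of \eqref{hc0} does not linearize the equation, but it obeys a maximum principle.

Let us explain this formally. Large clusters are transported with the velocity
\[
V(t,x)=u(t)x^\gamma-q .
\]
If $\partial_tf+\partial_x(Vf)=0$ and $W=\int_x^\infty f$, then along characteristics
\[
\dot W=0,\qquad \ddt\sqrt f=-\tfrac12V_x\sqrt f,\qquad
\ddt(\log f)_x=-V_x(\log f)_x-V_{xx}.
\]
Since $V_x>0$, the logarithmic derivative of $f$ is damped faster than $W+\sqrt f$. This suggests that, for unimodal $f$ and suitable constants $A$ and $B$,
\begin{equation}\label{hc}
\psi(x):=x^{-A}f(x)\exp\Big(-B\int_0^x\big(W+\sqrt f\,\big)\Big)
\end{equation}
remains decreasing. Here $\int_0^xW=\int\min\{x,y\}f(y)\,\mathrm dy$ is a cumulative mass. Together with the bound on the mass, the monotonicity of $\psi$ gives $x(\log f)_x\le C$. Then $f$ cannot form a narrow peak, and a fixed fraction of the clusters is always small enough to dissolve.

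The paper is organized as follows. Section~\ref{sec:change} introduces the linear equation for the large clusters and the variables in which we study it. In Section~\ref{sec:red} we compare the solution of \eqref{bd} with a unimodal solution of that equation. Section~\ref{sec:rates} contains our main results, Theorems~\ref{thm:main} and~\ref{thm:const}, and the discrete version of \eqref{hc}, Proposition~\ref{prp:hc}. A rough algebraic decay estimate, which is needed to start the argument, is proved at the end in Lemma~\ref{lem:entropy}.

\section{The change of variables}\label{sec:change}

We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. Constants may depend on the coefficients and on the solution, but not on $t$ or $l$. A quantity is $O(t^{-\infty})$ if it is $O(t^{-k})$ for every $k$.

Regard $c_1=z_s+u$ as a given positive, bounded and continuous function, and set $J_l[f]:=a_lc_1f_l-b_{l+1}f_{l+1}$. We consider the linear equation
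\begin{equation}\label{lin}
\dot f_l=J_{l-1}[f]-J_l[f]\quad(l\ge l_0),\qquad f_{l_0-1}=0 .
\end{equation}
We take $l_0=2$ unless stated otherwise. Solutions are understood to be non-negative, with all moments locally bounded in time. This is the forward equation of a birth and death process with sublinear rates, and we use its standard properties. It is uniquely solvable, and its solutions are the limits of those of the finite systems with $f_{L+1}=0$. Nonzero solutions become positive instantly. The comparison principle holds, also with sources and boundary values.

If $\phi_l(t)$ grows polynomially in $l$ and is Lipschitz in $t$, then
\begin{equation}\label{dual}
\ddt\sum_{l\ge l_0}\phi_lf_l=\sum_{l\ge l_0}(\partial_t\phi+\cL\phi)_lf_l-\phi_{l_0-1}b_{l_0}f_{l_0},
\end{equation}
where $(\cL\phi)_l:=c_1a_l(\phi_{l+1}-\phi_l)-b_l(\phi_l-\phi_{l-1})$. For $\phi_l=l$ this is the velocity
\[
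V_l:=c_1a_l-b_l=ul^\gamma-q .
\]

Our first variables are the cumulative sums $W_l[f]:=\sum_{j\ge l}f_j$, which were used for \eqref{bd} in \cite{LM,CEL19}. They satisfy
\begin{equation}\label{tail}
\dot W_l=c_1a_{l-1}(W_{l-1}-W_l)-b_l(W_l-W_{l+1}),\qquad l\ge2,
\end{equation}
with $W_1=W_2$. This equation also has a comparison principle.

\begin{lem}[Dissolution of subcritical clusters]\label{lem:dissolve}
Let $f$ solve \eqref{lin}, and let $u\ell^\gamma\le q/2$ on $[t,t+2\ell/q]$ for some $\ell>0$. Then
\[
W_2[f](t+2\ell/q)\le\sum_{l\ge2}\min\{1,l/\ell\}f_l(t).
\]
\end{lem}

\begin{proof}
Take $\phi_l(\tau)=\min\{1,(l+q(\tau-t)/2)/\ell\}$ in \eqref{dual}. Where $\phi_l<1$ we have $\partial_\tau\phi+\cL\phi\le(q/2+V_l)/\ell\le0$. Where $\phi_l=1$ the same expression is clearly non-positive. At the final time $\phi\equiv1$.
\end{proof}

Our second variables are the ratios $r_l:=f_{l+1}/f_l$. Thus $\log r_l$ is the discrete logarithmic derivative of $f$. With the convention $1/r_{l_0-1}=0$,
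\begin{equation}\label{ratio}
\ddt\log r_l=H_{l+1}-H_l,\qquad
H_l:=\frac{\dot f_l}{f_l}=\frac{c_1a_{l-1}}{r_{l-1}}-c_1a_l-b_l+b_{l+1}r_l .
\end{equation}
Note that $H_{l+1}-H_l$ is nondecreasing in $r_{l-1}$ and in $r_{l+1}$.

\begin{dfn}[Unimodal class]
For $0<r_*\le1$, let $\cU(r_*)$ be the set of positive sequences with finite moments such that $\min\{r_l,r_*\}$ is nonincreasing in $l$. We put $\cU:=\cU(1)$. The \emph{mode} $l_*$ of $f\in\cU$ is the first index with $r_l<1$.
\end{dfn}

A sequence in $\cU$ is nondecreasing up to its mode, and is decreasing and log-concave afterwards. Log-concavity was used for related coarsening models in \cite{C11,CDW}.

\begin{lem}\label{lem:class}
Let $l_0\ge1$. The class $\cU(r_*)$ is preserved by \eqref{lin} as long as $c_1\ge z_sr_*$.
\end{lem}

\begin{proof}
Let $H_l(r)$ be the expression in \eqref{ratio} with $r_{l-1}=r_l=r$. With $d_l:=a_l-a_{l-1}$ and $a_0=0$,
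\begin{align*}
H_l(r)={}&\Big(\frac{c_1}r-z_s\Big)\big((1-r)a_l-d_l\big)\\
&+z_s\big(r(d_{l+1}-d_l)-(1-r)d_l\big)-q(1-r).
\end{align*}
The sequences $a_l$, $-d_l$ and $d_{l+1}-d_l$ are increasing and concave, because the derivatives of $x^\gamma$ alternate in sign. Hence, for $r\le r_*$, the difference $G_l(r):=H_{l+1}(r)-H_l(r)$ is non-negative and nonincreasing in $l$.

It suffices to treat the finite systems. We must show that the locally Lipschitz function
\[
Y(t):=\max_{i<k}\big(\log\min\{r_k,r_*\}-\log r_i\big)
\]
stays non-positive. Suppose that $Y>0$ is attained at $(i,k)$. Then $r_i<r_*$ and, by maximality, $r_{i\pm1}\ge r_i$. So $\ddt\log r_i\ge G_i(r_i)\ge0$. At almost every such time with $r_k\ge r_*$, this gives $\dot Y\le0$. If $r_k<r_*$, maximality gives $r_{k\pm1}\le r_k$, and therefore
\[
\ddt\log r_k\le G_k(r_k)\le G_i(r_k)\le G_i(r_i)+CY
\]
on bounded time intervals. These inequalities also hold at the two ends of the system, where $r_{l_0-1}=\infty$ and $r_L=0$. Thus $\dot Y\le CY$ a.e. on $\{Y>0\}$, and Gronwall's lemma applies.
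\end{proof}

\begin{lem}\label{lem:shape}
Let $(f_l)_{l\ge2}\in\cU$, and put $W_l=W_l[f]$, $N=W_2$ and $m=\sum lf_l$. Then
\[
f_l\sum_{j\ge l}W_j\le W_l^2,\qquad W_l\le e^2Ne^{-lN/(em)},\qquad l_*\le\frac{2m}N .
\]
Moreover $W_l+lf_l\ge N$ for $l\le l_*$.
\end{lem}

\begin{proof}
The quotient $W_l/f_l=1+r_l+r_lr_{l+1}+\cdots$ is nonincreasing in $l$. For $l<l_*$ this is because $f$ is nondecreasing, and for $l\ge l_*$ it is because $r$ is nonincreasing. So $W$ is log-concave and $W_{l+k}\le W_l(1-f_l/W_l)^k$. Summing in $k$ gives the first inequality. For $L=\lceil em/N\rceil$ we have $W_L\le N/e$, and hence $W_{2+k(L-2)}\le Ne^{-k}$. This gives the second. Finally, the monotonicity of $f$ on $[2,l_*]$ gives $\sum_{l\le l_*}lf_l\ge\frac{l_*}2\sum_{l\le l_*}f_l$, and also $N-W_l\le lf_l$ for $l\le l_*$. The last two claims follow.
\end{proof}

\section{Reduction to unimodal solutions}\label{sec:red}

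From now on we assume that
\begin{equation}\label{data}
c(0)\ge0\text{ is finitely supported},\qquad c_1(0)>0,\qquad\rho>\rho_s .
\end{equation}
The entropy and its dissipation are
\[
F:=\sum_{l\ge1}\Big(c_l\log\frac{c_l}{\bar c_l}-c_l+\bar c_l\Big),\qquad
D:=\sum_{l\ge1}J_l\log\frac{a_lc_1c_l}{b_{l+1}c_{l+1}} .
\]

\begin{prp}[Known results, \cite{BCP,BC}]\label{prp:known}
Under \eqref{coef} and \eqref{data}, system \eqref{bd} has a unique global solution. It conserves mass, it is positive for $t>0$, and its moments are locally bounded in time. The function $F$ is locally absolutely continuous for $t>0$, with $\dot F=-D$. Finally, $c_l(t)\to\bar c_l$ as $t\to\infty$ for every $l$.
\end{prp}

We record two properties of the equilibria. Since $z_j-z_l\gtrsim j^{-\gamma}$ for $j\le l/2$, the product formula for $Q_l$ gives
\begin{equation}\label{equil}
Q_lz^l\lesssim e^{-l^{1-\gamma}/C},\qquad
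|Q_lz^l-Q_l\tilde z^l|\lesssim|z-\tilde z|\,e^{-l^{1-\gamma}/C}
\end{equation}
for $0\le z,\tilde z\le z_l$. It also gives $\bar c_l\ge e^{-Cl^{1-\gamma}}$.

As the concentrations are bounded, $|c_l-\bar c_l|^2\lesssim F$. Lemma~\ref{lem:entropy} below, which uses nothing from the rest of this section, therefore provides $\theta\in(0,\gamma)$ such that
\begin{equation}\label{rough}
\sup_{l\ge1}|c_l-\bar c_l|\lesssim t^{-\theta},\qquad
M:=\sum_{l\ge1}l^{2-\gamma}c_l\lesssim t^{1-\theta}\qquad(t\ge1).
\end{equation}
In particular $|u|\lesssim t^{-\theta}$.

As in \cite{P97,N}, we separate off the small clusters, which are close to equilibrium. Let $K(t):=\lfloor t^{\theta/4}\rfloor$, and fix any $T$ with $K(T)\ge2$. For $t\ge T$ let $s$ be the continuous solution of
\[
s_1=c_1,\qquad\dot s_l=J_{l-1}[s]-J_l[s]\quad(2\le l\le K(t)),\qquad s_l=0\quad(l>K(t)),
\]
with $s_l(T)=0$ for $l\ge2$. Then $g:=c-s$ solves \eqref{lin} with the additional source $\sigma:=c_1a_Ks_K$ at $l=K+1$. Both $s$ and $g$ are non-negative. We set
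\[
N_g:=\sum_{l\ge2}g_l,\qquad S_g:=\sum_{l\ge2}l^\gamma g_l .
\]
We also write $u^+(t)$ and $u^-(t)$ for the maximum and the minimum of $u$ on $[t-t^{\theta/2},t]$.

\begin{lem}\label{lem:split}
For large $t$ we have $\sigma=O(t^{-\infty})$ and, for each $p\ge0$,
\begin{equation}\label{small}
\sum_{l\ge1}l^p|s_l-\bar c_l|\lesssim|u^+|+|u^-|+O(t^{-\infty}).
\end{equation}
Moreover,
\begin{equation}\label{large}
\sum lg_l\to\rho-\rho_s,\qquad S_g\gtrsim t^{\theta-1},\qquad N_g\ge W_{K+1}[g]\gtrsim t^{-1/(1-\gamma)},
\end{equation}
and
\begin{equation}\label{ueq}
\frac q2N_g-C(u-u^-)\le\dot u+uS_g\le CN_g+C(u^+-u).
\end{equation}
\end{lem}

\begin{proof}
Fix a large $t$ and put $K_0=K(t/2)$. Let $e_l(z)=Q_lz^l$ for $l\le K_0$, and $e_l(z)=0$ otherwise. On $[t-t^{\theta/2},t]$ we have $|u|K(t)^\gamma\le q/2$. For either sign take the constant $z=z_s+u^\pm(t)$, and put $e=e(z)$ and $d=\pm(s-e)$. Then
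\[
J_l[e]=(c_1-z)a_le_l+za_{K_0}e_{K_0}\mathbf 1_{l=K_0}.
\]
The last term is $O(t^{-\infty})$ by \eqref{equil}. The sequence $a_le_l$ is nonincreasing, and $d_1=\pm(c_1-z)\le0$. Hence the positive part of $d$ is a subsolution of \eqref{lin} on this interval, up to sources $O(t^{-\infty})$ at $l=K_0$ and $l=K_0+1$. It vanishes for $l>K(t)$, and $V_l\le-q/2$ for $l\le K(t)$. So $E:=\sum(l-1)(d_l)_+$ is bounded and satisfies
\[
\dot E\le-\frac q{2K(t)}E+O(t^{-\infty}).
\]
The interval has length at least $K(t)^2$, so $E(t)=O(t^{-\infty})$. That is,
\begin{equation}\label{squeeze}
e_l(z_s+u^-)-O(t^{-\infty})\le s_l(t)\le e_l(z_s+u^+)+O(t^{-\infty})
\end{equation}
uniformly for $l\le K(t)$. Together with \eqref{equil}, this proves \eqref{small} and the bound on $\sigma$.

The first claim in \eqref{large} follows from \eqref{small}. The second follows from \eqref{rough} and $(\sum lg_l)^2\le S_gM$. By \eqref{rough}, $\sum_{l\le K}l|c_l-\bar c_l|\to0$, and so $\sum_{l>K}lc_l\to\rho-\rho_s$. H\"older's inequality then gives $W_{K+1}[g]=W_{K+1}[c]\gtrsim M^{-1/(1-\gamma)}$, which proves the third.

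Equation \eqref{bd1} reads $\dot u=-2c_1^2+\sum_{l\ge2}k_lc_l$, where $k_l=-V_l+b_2\mathbf 1_{l=2}$. If $c$ is replaced by $e(c_1)$, the right-hand side becomes $-J_{K_0}[e(c_1)]=O(t^{-\infty})$. Therefore
\[
\dot u=qN_g-uS_g+b_2g_2+\sum_{l=2}^Kk_l\big(s_l-e_l(c_1)\big)+O(t^{-\infty}).
\]
As $0\le k_l\le C$ for $l\le K$, \eqref{ueq} follows from \eqref{squeeze}, \eqref{equil} and \eqref{large}.
\end{proof}

\begin{lem}\label{lem:positive}
We have $u(t)>0$ for all large $t$.
\end{lem}

\begin{proof}
Let $k=1+1/(1-\gamma)$. Take $T_0$ large, and then $\Theta>0$ such that $u>-\Theta t^{-k}$ on $[T_0/2,T_0]$. At a first later time of equality we would have $u-u^-\le C\Theta t^{\theta/2-k-1}$. By \eqref{large} and \eqref{ueq},
\[
\dot u\ge\Theta t^{-k-1}\big(C^{-1}t^\theta-Ct^{\theta/2}\big)>k\Theta t^{-k-1},
\]
which is impossible. So $u>-\Theta t^{-k}$ for all $t\ge T_0$.

Consequently, at large times with $u\le0$, \eqref{ueq} gives $\dot u\ge\frac q2N_g-Ct^{-k}\gtrsim t^{1-k}$. In view of the lower bound just proved, $u$ cannot remain non-positive on $[t,t+1]$ for large $t$. Once it is positive, it cannot return to zero.
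\end{proof}

We now fix $T$ so large that $u>0$ on $[T,\infty)$, and define $s$ and $g$ with this $T$.

\begin{thm}[Comparison with a unimodal solution]\label{thm:red}
There is a solution $f$ of \eqref{lin} on $[T,\infty)$ such that $f(t)\in\cU$ and
\begin{equation}\label{equiv}
W_l[g]\asymp W_l[f]\quad(l\ge2),\qquad\sum lf_l\asymp1 .
\end{equation}
The number $N:=W_2[f]$ tends to zero, and
\begin{equation}\label{uN}
0\le-\dot N\lesssim N^2,\qquad u\asymp N^\gamma,\qquad W_l[f]\lesssim Ne^{-lN/C}.
\end{equation}
There is also $\delta\in(0,1)$ such that
\begin{equation}\label{bulk}
\sum_{j\ge l}W_j[f]\gtrsim1,\qquad W_l[f]\gtrsim N,\qquad f_l\lesssim N^2\qquad\text{for }2\le l\le\delta/N .
\end{equation}
\end{thm}

\begin{proof}
\step{Step 1: Choice of $f(T)$.}
Let $n$ be the largest index with $c_n(0)>0$. Let $p$ solve \eqref{lin} with $l_0=n$ and $p_l(0)=\mathbf 1_{l=n}$. For $l>n$, the sequences $c$ and $p$ solve the same equations with zero initial data. Their boundary values $c_n$ and $p_n$ are positive and continuous on $[0,T]$. By comparison, $c_l(T)\asymp p_l(T)$ for $l\ge n$.

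Let $r_*=\min\{1,\min_{[0,T]}c_1/z_s\}$. Approximating $p(0)$ by the sequences $\varepsilon^{l-n}$ and using Lemma~\ref{lem:class}, we get $p(T)\in\cU(r_*)$. For any $\lambda>T$, the function $\phi_l=e^{(\lambda-t)l-C_\lambda t}$ satisfies $\partial_t\phi+\cL\phi\le0$ on $[0,T]$ if $C_\lambda$ is large. Testing the finite systems with it shows that $p(T)$ decays faster than any exponential. So $p_{L+1}(T)<r_*p_L(T)$ for some $L>n$, and the ratios are nonincreasing from $L$ on. The sequence $f_l(T):=p_{\max\{l,L\}}(T)$, $l\ge2$, thus belongs to $\cU$ and is comparable to $c_l(T)=g_l(T)$. By Lemma~\ref{lem:class}, the corresponding solution $f$ stays in $\cU$.

\step{Step 2: Comparison of the cumulative sums.}
The sums $W_l[g]$ satisfy \eqref{tail} with the source
\[
0\le\sigma\mathbf 1_{l\le K+1}\le\frac\sigma{W_{K+1}[g]}\,W_l[g].
\]
The quotient is integrable on $[T,\infty)$ by Lemma~\ref{lem:split}. Comparison gives $W_l[g]\asymp W_l[f]$, and then $\sum lf_l\asymp1$ by \eqref{large}.

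Since $\sum_{j\ge2}W_j[f]=\sum(l-1)f_l\asymp1$, the first bound in \eqref{bulk} holds for small $\delta$. Lemma~\ref{lem:shape} now gives the third one. It also gives $-\dot N=b_2f_2\lesssim N^2$ and the exponential bound in \eqref{uN}. For $j\ge l$ we then have $W_j[f]\lesssim(NW_l[f])^{1/2}e^{-jN/C}$. Summing in $j$ gives the second bound in \eqref{bulk}. Summation by parts now shows that
\begin{equation}\label{moments}
\sum l^pg_l\asymp\sum l^pf_l\asymp N^{1-p}\qquad\text{for each }p\ge0 .
\end{equation}

\step{Step 3: The supersaturation.}
Apply Lemma~\ref{lem:dissolve} with $\ell$ a small multiple of $t^{\theta/\gamma}$. It gives $N(2t)\lesssim1/\ell$, and hence $N^\gamma\lesssim t^{-\theta}$. As $1/N$ is Lipschitz, $N$ varies by a bounded factor on $[t-t^{\theta/2},t]$.

Take $T_1\ge2T$ large, and then $\Theta$ so large that $\Theta^{-1}N^\gamma<u<\Theta N^\gamma$ on $[T,T_1]$. Consider the first later time at which one of these inequalities fails. If $u=\Theta^{-1}N^\gamma$, then $u^-=u$ because $N$ is nonincreasing. By \eqref{ueq} and \eqref{moments}, $\dot u\ge(C^{-1}-C\Theta^{-1})N>0$, a contradiction. If $u=\Theta N^\gamma$, then $u^+-u\le C\Theta t^{\theta/2}N^{1+\gamma}$, and
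\[
-C\Theta N^{1+\gamma}\le\ddt(\Theta N^\gamma)\le\dot u\le CN-C^{-1}\Theta N+C\Theta t^{\theta/2}N^{1+\gamma}.
\]
Here $C$ does not depend on $\Theta$ or $T_1$. Since $N^\gamma\lesssim t^{-\theta}$, this is impossible when both are large.
\end{proof}

\section{Coarsening rates}\label{sec:rates}

We can now state our main result.

\begin{thm}[Coarsening law]\label{thm:main}
Assume \eqref{coef} and \eqref{data}. For all large $t$ the solution of \eqref{bd} satisfies
\[
c_1(t)-z_s\asymp t^{-\gamma},\qquad F(t)\asymp t^{-\gamma},
\]
and, for each $p\ge0$,
\[
\sum_{l\ge1}l^p|c_l(t)-\bar c_l|\asymp t^{\max\{-\gamma,\,p-1\}} .
\]
In addition, there is $C>0$ such that
\[
\sum_{l\ge t/C}c_l(t)\ge\frac1{Ct},\qquad
\sum_{l\ge j}c_l(t)\le\frac Ct\,e^{-j/(Ct)}\quad\text{for all }j\ge t^{1/4}.
\]
\end{thm}

From \eqref{uN} we already know that $N\gtrsim1/t$. The difficulty is the opposite inequality, for which we need the transformation \eqref{hc}.

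\begin{prp}[Absence of narrow peaks]\label{prp:hc}
There are $t_0\ge T$, $A>0$, $\kappa\ge1$ and a positive solution $h$ of \eqref{lin} on $[t_0,\infty)$ such that
\[
W_l[f]\le W_l[h]\le\kappa W_l[f],\qquad h_{l+1}\le e^{A/l}h_l\qquad(l\ge2,\ t\ge t_0).
\]
\end{prp}

\begin{proof}
We will choose a constant $B\ge1$, and then $t_0$ large. In this proof, constants denoted by $C_B$ may depend on $B$ but not on $t_0$. The constants in $\lesssim$, $O(\cdot)$ and $C$ depend on neither.

\step{Step 1: A good starting time.}
Let $\mu=\max_lf_l$. We claim that there are arbitrarily large times at which
\begin{equation}\label{nash}
\mu\lesssim N^{(3+\gamma)/2}.
\end{equation}
We use Nash's argument \cite{Nash}. Let $t_1$ be large and $N_1=N(t_1)$. By \eqref{uN}, $N\asymp N_1$ on $[t_1,t_1+2/N_1]$. If the mode of $f$ satisfies $l_*\le\delta/N$ at some time in this interval, then \eqref{nash} follows from \eqref{bulk}. Otherwise consider $\Psi=\sum f_l^2$. Since $c_1\ge z_s$ and $a_l$ is concave,
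\begin{align*}
\dot\Psi={}&-\sum_{l\ge1}(c_1a_l+b_{l+1})(f_{l+1}-f_l)^2\\
&+\sum_{l\ge2}\big(z_s(a_{l+1}-a_l)-c_1(a_l-a_{l-1})\big)f_l^2\\
\le{}&-z_sl_*^\gamma\sum_{l\ge l_*}(f_{l+1}-f_l)^2 .
\end{align*}
The sequence $f$ drops from $\mu$ to at most $\mu/2$ within distance $2N/\mu$ of $l_*$. So the last sum is at least $\mu^3/(8N)$. As $\Psi\le N\mu$,
\[
-\dot\Psi\gtrsim N_1^{-1-\gamma}\mu^3\gtrsim N_1^{-4-\gamma}\Psi^3 .
\]
Hence $\Psi(t_1+1/N_1)\lesssim N_1^{(5+\gamma)/2}$. Integrating the first inequality over the second half of the interval, we find a time with $\mu^3\lesssim N_1^{2+\gamma}N_1^{(5+\gamma)/2}$. This is \eqref{nash}.

Let $t_0$ be such a time, and $N_0=N(t_0)$. Let $h$ solve \eqref{lin} with $h_l(t_0)=\max_{j\ge l}f_j(t_0)$. Then $h(t_0)$ is nonincreasing, and $h(t)\in\cU$ for $t\ge t_0$. At time $t_0$ the sequences $h$ and $f$ agree for $l\ge l_*$, while for $l<l_*$
\[
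W_l[h]\le W_l[f]+(l_*-l)\mu,\qquad W_l[f]\ge(l_*-l)\frac{N_0}{2l_*}.
\]
The second inequality holds because $W_l[f]\ge N_0/2$ or $f_l\ge N_0/(2l_*)$, by Lemma~\ref{lem:shape}. The same lemma gives $l_*\lesssim1/N_0$. By comparison, for all $t\ge t_0$,
\begin{equation}\label{kappa}
W_l[f]\le W_l[h]\le\kappa W_l[f],\qquad1\le\kappa\lesssim N_0^{-(1-\gamma)/2}.
\end{equation}

\step{Step 2: The Hopf-Cole transform.}
From now on $W_l$, $r_l$ and $H_l$ refer to $h$. We define
\begin{gather*}
\pi_l:=(l-1)l^{1-\gamma},\qquad\omega_l:=B\big(W_l+\sqrt{h_l}\big),\qquad\beta_l:=\min\{\omega_l,BN_0\},\\
\psi_l:=\frac{h_l}{\pi_l}\exp\Big(-\sum_{2\le j<l}\beta_j\Big),
\end{gather*}
and we assume that $BN_0\le1$ and $N_0\le\delta/4$. We will prove that $\psi$ is strictly decreasing in $l$ at all times. Setting
\[
r_l^\circ:=\frac{\pi_{l+1}}{\pi_l}=\frac l{l-1}\Big(1+\frac1l\Big)^{1-\gamma},\qquad\zeta_l:=\log\frac{r_l}{r_l^\circ},
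\]
this means that $\zeta_l<\beta_l$ for all $l\ge2$.

We first show that if $\zeta_j\le\beta_j$ for all $j$ at some time, then at that time
\begin{equation}\label{omega}
\omega_l\le C_B\,\kappa\min\{N,1/l\}\qquad\text{whenever }r_l\ge1 .
\end{equation}
For $l\le\delta/N$, Lemma~\ref{lem:shape}, \eqref{bulk} and \eqref{kappa} give $\sqrt{h_l}\lesssim W_l\le\kappa N$. Let $l>\delta/N$. For $l/2\le j\le l$ we have $W_j\lesssim\kappa/l$ and $h_j\le h_l$. Therefore
\[
\log r_j\le X:=C_B\big(\kappa/l+\sqrt{h_l}\big),
\]
where we may assume $X\ge2/l$. So $h_j\ge h_l/e$ for $l-1/X\le j\le l$, and summing over these $j$ gives $h_l/X\lesssim\kappa/l$. This implies $\sqrt{h_l}\le C_B\kappa/l$, and \eqref{omega} follows.

In view of \eqref{omega}, the proposition is proved once $\zeta_l<\beta_l$ is known for all $l$ and $t\ge t_0$. This inequality holds at $t_0$, and it holds whenever $r_l\le1$. Since $h(t)\in\cU$, continuity shows that $r_l<1$ for all large $l$, locally uniformly in time. So if the inequality fails, there are a first time $t$ and an index $l$ with
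\[
\beta:=\zeta_l=\beta_l,\qquad r_l>1,\qquad\zeta_j\le\beta_j\quad\text{for all }j .
\]

\step{Step 3: The inequality at a contact point.}
Put $Z:=\beta+1/l$. We claim that
\begin{equation}\label{contact}
0\le-\frac q{l^2}+2ul^{\gamma-2}-\frac\gamma2ul^{\gamma-1}\beta+Cl^\gamma\beta Z^2 .
\end{equation}
In terms of $\zeta$, equation \eqref{ratio} reads $\dot\zeta_l=H_{l+1}-H_l$, with
\[
H_l=H_l^\circ+P_l^+(e^{\zeta_l}-1)-P_l^-(1-e^{-\zeta_{l-1}})
\]
and
\begin{gather*}
P_l^+=z_sl^\gamma\frac{l+1}{l-1}+qr_l^\circ,\qquad P_l^-=c_1l^\gamma\frac{l-2}l,\\
H_l^\circ=\frac{2z_sl^{\gamma-1}}{l-1}+q(r_l^\circ-1)-2ul^{\gamma-1}.
\end{gather*}
Since $P_2^-=0$, we may give $\zeta_1$ any value. Writing $\Delta$ for the forward difference in $l$, and using $r_l^\circ-r_{l+1}^\circ\ge l^{-2}$, we find
\begin{equation}\label{coeffs}
\begin{gathered}
\Delta H_l^\circ\le-ql^{-2}+2ul^{\gamma-2},\qquad P_l^+-P_l^-=-V_l+O(l^{\gamma-1}),\\
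\Delta P_l^\pm=O(l^{\gamma-1}),\qquad\Delta(P_l^+-P_l^-)=-\gamma ul^{\gamma-1}+O(l^{\gamma-2}).
\end{gathered}
\end{equation}
Suppose for a moment that $\zeta_{l\pm1}=\beta\pm\eta+O(\beta Z^2)$ with $\eta=O(\beta Z)$. Then Taylor expansion and \eqref{coeffs} give
\begin{equation}\label{zeta}
H_{l+1}-H_l=\Delta H_l^\circ-\gamma ul^{\gamma-1}\beta-V_l\eta+O(l^\gamma\beta Z^2).
\end{equation}

If $\beta=BN_0$, then $\dot\zeta_l\ge0$ and $\zeta_{l\pm1}\le\beta$. Replacing $\zeta_{l\pm1}$ by $\beta$ can only increase $H_{l+1}-H_l$. So \eqref{zeta} with $\eta=0$ proves \eqref{contact}.

Otherwise $\beta=\omega_l$ and $\dot\zeta_l-\dot\omega_l\ge0$, where
\begin{equation}\label{omegadot}
\dot\omega_l=Bh_l\big(P_l^-e^{-\zeta_{l-1}}-b_l\big)+\tfrac12B\sqrt{h_l}\,H_l .
\end{equation}
We have $B\sqrt{h_l}\le\beta$, $Bh_l\le\beta^2$ and $\log r_l=(2-\gamma)/l+\beta+O(l^{-2})$. Hence
\begin{equation}\label{eta}
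\eta:=\omega_{l+1}-\omega_l=-Bh_l+\tfrac12B\sqrt{h_l}\log r_l+O(\beta Z^2)=O(\beta Z),
\end{equation}
and $\zeta_{l+1}\le\beta+\eta$. For $l\ge3$ the constraint $\zeta_{l-1}\le\omega_{l-1}$ reads
\[
\zeta_{l-1}\le\beta+\frac{Bh_l}r+B\sqrt{h_l}\,\big(r^{-1/2}-1\big),\qquad r=r_{l-1}^\circ e^{\zeta_{l-1}} .
\]
The right-hand side is positive and decreasing in $\zeta_{l-1}$. So $\zeta_{l-1}\le\zeta^*$, where $\zeta^*\in(0,\beta+\beta^2]$ is the value giving equality. For this value $r=1+O(Z)$, and so $\zeta^*=\beta+O(\beta Z)$. It follows that $\log r=\log r_l+O(Z^2)$. Inserting this once more and using \eqref{eta}, we get
\[
\zeta^*=\beta-\eta+O(\beta Z^2).
\]
For $l=2$ we simply set $\zeta^*=\beta-\eta$.

For fixed $h_l$ and $\zeta_l$, the expression for $\dot\zeta_l-\dot\omega_l$ is nondecreasing in $\zeta_{l-1}$ and $\zeta_{l+1}$. We may therefore evaluate it at $\zeta_{l-1}=\zeta^*$ and $\zeta_{l+1}=\beta+\eta$. For these values \eqref{zeta} holds, and
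\begin{gather*}
P_l^-e^{-\zeta^*}-b_l=V_l+O(l^\gamma Z),\\
H_l=H_l^\circ-V_l\beta+O(l^\gamma Z^2)=-V_l\log r_l-\gamma ul^{\gamma-1}+O(l^\gamma Z^2).
\end{gather*}
By \eqref{eta}, the right-hand side of \eqref{omegadot} becomes
\[
-V_l\eta-\frac\gamma2ul^{\gamma-1}B\sqrt{h_l}+O(l^\gamma\beta Z^2).
\]
We subtract this from \eqref{zeta}. The terms $V_l\eta$ cancel, and $B\sqrt{h_l}\le\beta$ gives \eqref{contact}.

\step{Step 4: Choice of the constants.}
We first choose $B$ so that
\begin{equation}\label{chooseB}
2ul^{\gamma-2}\le\frac q{2l^2}+\frac\gamma4ul^{\gamma-1}\beta .
\end{equation}
This is clear if $ul^\gamma\le q/4$. If not, then $lN\gtrsim1$ by \eqref{uN}. Since $r_l>1$, Lemma~\ref{lem:shape} gives $W_l+lh_l\ge N$. Together with $N_0\ge N$, this yields
\[
l\beta\ge B\min\big\{lN/2,\ (lN/2)^{1/2}\big\}\gtrsim B .
\]
So $l\beta\ge8/\gamma$ for a fixed large $B$, which gives \eqref{chooseB}.

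Next let $\nu=\min\{N,1/l\}$. By $\beta\le BN_0$, \eqref{omega} and \eqref{kappa},
\[
\beta^2\le C_BN_0^{1-\gamma}(\kappa\nu)^{1+\gamma}\le\varepsilon\nu^{1+\gamma},\qquad\varepsilon:=C_BN_0^{(1-\gamma)^2/2}.
\]
Hence $l^\gamma\beta\le\sqrt\varepsilon$ and $l\beta^2\le\varepsilon N^\gamma\lesssim\varepsilon u$. Therefore
\[
l^\gamma\beta Z^2\lesssim\sqrt\varepsilon\,l^{-2}+\varepsilon ul^{\gamma-1}\beta .
\]
For $t_0$ large, $\varepsilon$ is as small as we wish. Then \eqref{chooseB} makes the right-hand side of \eqref{contact} negative, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $h$ be given by Proposition~\ref{prp:hc}. Constants may now depend on $t_0$, so that $N_h:=W_2[h]\asymp N$. Let $t$ be large. By \eqref{uN} and the monotonicity of $N$, we can take $\ell\asymp1/N(t)$ such that $u\ell^\gamma\le q/2$ at all later times. As $h$ has bounded mass, we can also take $L\asymp1/N(t)$ such that $W_L[h]\le N_h/2$ at time $t$.

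The bound $h_{l+1}\le e^{A/l}h_l$ shows that $h_l\lesssim h_j$ for $\ell/4\le j\le\ell/2<l\le L$. Consequently $\sum_{j\le\ell/2}h_j\gtrsim N_h$. By Lemma~\ref{lem:dissolve}, there are $C$ and $\varepsilon>0$ such that
\[
N_h\big(t+C/N_h(t)\big)\le(1-\varepsilon)N_h(t)\qquad\text{for all large }t .
\]
Starting from a large $t_1$, put $t_{k+1}=t_k+C/N_h(t_k)$. The numbers $1/N_h(t_k)$ grow at least geometrically, so $t_{k+1}\lesssim1/N_h(t_k)$. By monotonicity, $N_h(t)\lesssim1/t$. Together with \eqref{uN}, this proves
\[
N\asymp1/t,\qquad u\asymp t^{-\gamma}.
\]

The two bounds on the number of large clusters follow from \eqref{equiv}--\eqref{bulk}, since $c_l=g_l$ for $l\ge t^{1/4}$. The upper bound on $\sum l^p|c_l-\bar c_l|$ follows from \eqref{small} and \eqref{moments}. For the lower bound it is enough to keep the terms $l=1$ and $l\ge t/C$.

Finally, for $x,y>0$ we have
\[
\frac x2\log\frac1y-\sqrt y\le x\log\frac xy-x+y\le|x-y|\Big(1+\log_+\frac xy\Big).
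\]
The first inequality, summed over $l\ge t/C$, gives $F\gtrsim t^{-\gamma}$. The second gives, at all times,
\begin{equation}\label{Fupper}
F\lesssim\sum_{l\ge1}l^{1-\gamma}|c_l-\bar c_l| .
\end{equation}
So $F\lesssim t^{-\gamma}$.
\end{proof}

We next turn to the constant in \eqref{lsw}. The LSW equation has a one-parameter family of self-similar solutions, with constants ranging over $[u_*,\infty)$; see \cite{NP} for $\gamma=1/3$. Only the smallest constant can occur as a limit for \eqref{bd}.

\begin{thm}[Selection of the constant]\label{thm:const}
Under the assumptions of Theorem~\ref{thm:main},
\[
0<\liminf_{t\to\infty}t^\gamma u(t)\le u_*\le\limsup_{t\to\infty}t^\gamma u(t)<\infty .
\]
\end{thm}

\begin{proof}
The outer inequalities are part of Theorem~\ref{thm:main}. For the inner ones we follow the dichotomy in the formal argument of \cite{LS}.

Suppose that $u\le\lambda u_*t^{-\gamma}$ for large $t$, with $0<\lambda<1$. The definition of $u_*$ gives $V_l\le\lambda l/t$. By \eqref{moments}, $M_p:=\sum l^pf_l\asymp t^{p-1}$. For $p\ge2$, \eqref{dual} yields
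\[
\dot M_p\le\frac{p\lambda}tM_p+C_pM_{p-2+\gamma}=\big(p\lambda+o(1)\big)\frac{M_p}t .
\]
This contradicts $M_p\asymp t^{p-1}$ as soon as $p\lambda<p-1$.

Suppose instead that $u\ge\lambda u_*t^{-\gamma}$ for large $t$, with $\lambda>1$. There are then $0<y_1<y_2$ such that $V_l\ge l/t$ for $y_1\le l/t\le y_2$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,y_1]$ and to $1$ on $[y_2,\infty)$. Then
\[
(\partial_t+\cL)\chi(l/t)=\frac1t\chi'(l/t)\Big(V_l-\frac lt\Big)+O(t^{\gamma-2})\ge-Ct^{\gamma-2}.
\]
Hence $\phi_l:=\big(\chi(l/t)-Ct^{\gamma-1}/(1-\gamma)\big)_+$ satisfies $\partial_t\phi+\cL\phi\ge0$ and $\phi_1=0$ for large $t$. By \eqref{dual}, $\sum\phi_lf_l$ is eventually positive and nondecreasing. But it is at most $N$, which tends to zero.
\end{proof}

It remains to prove the rough estimate behind \eqref{rough}. The proof uses only Proposition~\ref{prp:known} and the elementary bounds \eqref{equil} and \eqref{Fupper}. The idea of controlling the growth of the moment $M$ by the dissipation comes from \cite{KO,DP}.

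\begin{lem}[Algebraic decay of the entropy]\label{lem:entropy}
There is $\theta\in(0,\gamma)$ such that $F\lesssim t^{-2\theta}$ and $M=\sum l^{2-\gamma}c_l\lesssim t^{1-\theta}$ for $t\ge1$.
\end{lem}

\begin{proof}
Put $x_l=\sqrt{a_lc_l}$ and $\xi_l=x_{l+1}-(c_1/z_{l+1})^{1/2}x_l$. The inequality $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$ gives $\sum\xi_l^2\lesssim D$. Also $|J_l|\lesssim|\xi_l|(x_l+x_{l+1})$, so the Cauchy-Schwarz inequality gives
\begin{equation}\label{flux}
|\dot M|\lesssim\sum l^{1-\gamma}|J_l|\lesssim\sqrt{DM}.
\end{equation}
Both $F$ and $D$ are positive, since there is no equilibrium of mass $\rho$. We claim that for large $t$
\begin{equation}\label{eed}
F\lesssim\sqrt{DM}+D^{\gamma(1-\gamma)/16}.
\end{equation}
As $F$ is bounded, we may assume that $D$ is small. Let $n=\lceil D^{-1/2}\rceil$ and $R=D^{-(1-\gamma)/16}\le n$. Define $\tilde c_l=Q_lc_1^l$ if $z_l\ge c_1$, and $\tilde c_l=0$ otherwise.

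Let $l\le n$. If $z_l\ge c_1$, iterating the definition of $\xi$ upwards from the index $1$ gives $|x_l-\sqrt{a_l\tilde c_l}|\le\sum_{j<n}|\xi_j|$. If $z_l<c_1$, iterating downwards from $n$ gives $x_l\le x_n+\sum_{j<n}|\xi_j|$. Now $x_n^2\le\rho n^{\gamma-1}$ and $\sum_{j<n}|\xi_j|\lesssim\sqrt{nD}$. In both cases, then, $|c_l-\tilde c_l|\lesssim R^{-4}$. By \eqref{equil}, $\sum l|\tilde c_l-\bar c_l|\lesssim|u|$; here we use that $ul^\gamma>q$ when $\tilde c_l=0$. Therefore
\[
\sum_{l\le R}l|c_l-\bar c_l|\lesssim|u|+R^{-2}.
\]
This has two consequences. By \eqref{Fupper}, $F\lesssim|u|+R^{-\gamma}$. Moreover $\sum_{l>R}lc_l\ge(\rho-\rho_s)/2$, because $u\to0$ and $R$ is large.

Take $\phi_l=(l^{1-\gamma}-(R/2)^{1-\gamma})_+$. Summation by parts gives
\[
\sum\phi_lJ_l=\sum_{l\ge2}\big(\phi_lV_l+(\phi_l-\phi_{l-1})b_l\big)c_l=u\sum\phi_ll^\gamma c_l+O(R^{-\gamma}).
\]
Since $\sum\phi_ll^\gamma c_l\gtrsim\sum_{l>R}lc_l\gtrsim1$, \eqref{flux} yields $|u|\lesssim\sqrt{DM}+R^{-\gamma}$. This proves \eqref{eed}.

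With $k=8/(\gamma(1-\gamma))$, \eqref{eed} implies $D^{-1/2}\lesssim\sqrt M/F+F^{-k}$. Using \eqref{flux} and $\dot F=-D$, we get
\[
\ddt\sqrt M\le C\sqrt D\le-C\dot F\Big(\frac{\sqrt M}F+F^{-k}\Big).
\]
For $P\ge\max\{C,k\}$ it follows that $\ddt(F^P\sqrt M)\le-C\dot FF^{P-k}$. So $F^P\sqrt M$ is bounded. Then $-\dot F=D\gtrsim F^{2P+2}$, and hence $F\lesssim t^{-2\theta}$ for some $\theta\in(0,\gamma/2)$. Finally,
\[
\int_t^{2t}\sqrt D\le\sqrt{tF(t)}\lesssim t^{1/2-\theta}.
\]
Summing over dyadic intervals and using \eqref{flux} gives $M\lesssim t^{1-2\theta}$.
\end{proof}

\end{document}
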